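\documentclass[a4paper, oneside, 11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{q}{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\fW{\mathfrak W}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\Map}{Map}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Weinstein cobordisms and Liouville homotopies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct compact four-dimensional cobordisms between Stein fillable contact manifolds which carry arbitrarily many Weinstein structures that are Liouville homotopic but pairwise not Weinstein homotopic. We also show that an exact symplectomorphism can change the homotopy class of a Weinstein structure on a completed cobordism.
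\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A Weinstein structure on a compact cobordism consists of a Liouville form and a Morse function for which the Liouville field is gradient-like. One may deform the form alone, which is a Liouville homotopy, or deform both while allowing births and deaths of critical points, which is a Weinstein homotopy. The first relation is the one seen by symplectic invariants, and the second is the one generated by handle calculus.

\begin{q}
If two Weinstein structures on a compact cobordism are Liouville homotopic, are they Weinstein homotopic?
\end{q}

The answer is positive for flexible structures in dimension at least $6$, by the uniqueness theorem of Cieliebak and Eliashberg \cite[Chapter 14]{CE}. When the negative boundary is empty, the question is Problem 1.4 of Eliashberg's list \cite{E18}; see also \cite[Remark 2.23]{AEN}. Problem 1.5 of the same list is the special case where one structure is the pull-back of the other by a symplectomorphism. As far as we know, no counterexample has been found in any dimension, with or without negative boundary.

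We show that for cobordisms the answer is negative, even in the special case of a pull-back. The examples have dimension $4$ and both of their ends are Stein fillable. Their negative boundary is not empty and the proof relies on this, so the case of domains, for which the two problems of \cite{E18} are stated, remains open.

The results are stated in section \ref{sec:main}. The obstruction, defined in section \ref{sec:inv}, is a variant of the one with which Sadofschi Costa \cite{SC} disproved the relative Andrews--Curtis conjecture for $2$-complexes. Most of the work consists in making it vary within one Liouville homotopy class. This is done in sections \ref{sec:caps} and \ref{sec:link}, starting from a Lagrangian cap found by Lin \cite{Lin}.

\section{A non-uniqueness theorem}\label{sec:main}

\subsection{Exchanging two handles}

Contact structures are positive and cooriented. The \emph{trace} of a Legendrian link is the Weinstein cobordism obtained by attaching a $2$-handle along each component. Completions of cobordisms are taken at both ends.

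Let $L$ be a Legendrian link in a closed connected contact $3$-manifold $N$. We write $N_L$ for the result of contact $(+1)$-surgery on $L$, and $E(L)$ for the Weinstein cobordism from $N_L$ to $N$ made of $2$-handles with belt circles $L$. It is the trace of a link $L^*\subset N_L$, whose components are smoothly isotopic to the meridians of $L$. The Liouville flow identifies $N_L\setminus L^*$ with $N\setminus L$.

Suppose that $B\subset N$ is a Legendrian knot and that $Z$ is a Liouville cobordism, not necessarily Weinstein, such that $E(B)\cup Z$ is Liouville homotopic to a Weinstein cobordism. If $C$ is disjoint from $B$ and Legendrian isotopic to it, then $E(C)\cup Z$ has the same property. So $E(B\cup C)\cup Z$ gets two Weinstein structures, according to which of the two handles is absorbed into $Z$. The remaining handle is attached along a meridian $\mu_C$ of $C$ in the first case and along a meridian $\mu_B$ of $B$ in the second. Since the isotopy from $B$ to $C$ is allowed to cross $B$, these two elements of $\pi_1N_{B\cup C}$ can be quite different.

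Upside down, this resembles the construction of knots with a common trace by cancelling a $1$-handle against either of two $2$-handles; see \cite{Pic}, and \cite{CEK} for Stein traces. There the cancellations are themselves Weinstein homotopies. Ours will not be.

\subsection{Main results}

\begin{thm}\label{main}
For every $k\geq1$ there is a compact connected $4$-dimensional cobordism $W$ with $2^k$ Weinstein structures such that:
\begin{enumerate}
\item they are all Liouville homotopic, and the contact manifolds $\partial_\pm W$ are non-empty, connected and Stein fillable;
\item no two of them are Weinstein homotopic. In fact, no two of their Morse functions are joined by a generic path of functions with critical points of index at most $2$.
\end{enumerate}
\end{thm}

Paths of functions on a cobordism always have $\partial_\pm W$ as regular extremal level sets. On a completion, homotopies are required to be cylindrical outside a fixed compact set.

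\begin{cor}\label{main:cor}
\begin{enumerate}
\item The completion of $W$ carries $2^k$ pairwise non-homotopic Weinstein structures with the same symplectic form, whose Liouville forms differ by differentials of compactly supported functions.
\item There are a completed connected Weinstein cobordism $\fW$ of dimension $4$ and an exact symplectomorphism $f$ of it, preserving the Liouville form outside a compact set, such that $f^*\fW$ is not Weinstein homotopic to $\fW$.
\end{enumerate}
\end{cor}

\begin{rem}
Gluing a Weinstein filling $X_-$ to $\partial_-W$ gives a domain with $2^k$ Liouville homotopic Weinstein structures, no two of which are homotopic through Weinstein structures having $X_-$ as a regular sublevel set. Our invariant says nothing about homotopies that involve the handles of $X_-$.
\end{rem}

\section{An invariant of handle decompositions}\label{sec:inv}

Let $G=\mathrm{SU}(2)$ be the group of unit quaternions. Degrees of word maps into compact Lie groups were introduced in combinatorial group theory by Gerstenhaber and Rothaus \cite{GR}. Howie \cite{How} used spheres of representations into $G$, and Sadofschi Costa \cite{SC} showed that a degree over the identity of $G^m$ obstructs relative Andrews--Curtis equivalence. We compare instead the degrees over all central points. The invariance under algebraic moves is proved as in \cite[Proposition 4.3]{SC}.

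Let $W$ be a compact connected $4$-dimensional cobordism with $M=\partial_-W$ connected and non-empty, and assume that $s=\chi(W,M)\geq1$. Let $A$ be a closed connected oriented manifold of dimension $3s-1$ and let
\[\rho:\pi_1M\to\Map(A,G)\]
be a homomorphism to the group of continuous maps. We call $\rho$ \emph{admissible} if the kernel of $\pi_1M\to\pi_1W$ contains an element $\gamma$ such that $\rho(\gamma)$ is nowhere central.

Take a handle decomposition of $(W,M)$ with handles of index at most $2$. The union $W^1$ of a collar of $M$ with the handles of index $0$ and $1$ has fundamental group $\pi_1M*F_n$ for some $n$. The $2$-handles give $m=n+s$ elements $r_1,\dots,r_m$ of this group. Evaluating them with $\rho$ on $\pi_1M$ and with arbitrary values on the basis of $F_n$, we get a map
\[R:A\times G^n\to G^m.\]
If $\rho$ is admissible then $R$ takes values in $\Omega=G^m\setminus\{\pm1\}^m$. Indeed, a central value would give a representation $\pi_1W\to\mathrm{SO}(3)$ that is non-trivial on $\gamma$.

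The source of $R$ has dimension $3m-1$. Since $H_{3m-1}(G^m)=0$, the exact sequence of the pair $(G^m,\Omega)$ identifies $H_{3m-1}(\Omega)$ with the group of functions $\{\pm1\}^m\to\Z$ modulo constants: a cycle is sent to the multiplicities at the central points of a chain that it bounds. We define $\kappa_\rho\geq0$ to be the maximum minus the minimum of the function corresponding to $R_*[A\times G^n]$.

\begin{lem}\label{invariance}
For admissible $\rho$, the number $\kappa_\rho$ is well defined and is constant along generic paths of functions with critical points of index at most $2$. In particular it is invariant under Weinstein homotopy.
\end{lem}

\begin{proof}
By Cerf theory \cite{Cerf}, such a path changes the decomposition by isotopies, handle slides, and creations or cancellations of pairs of indices $(0,1)$ or $(1,2)$. These moves, and the choices in the definition, change the presentation by the following four operations.

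The first is a change of the free generators of $\pi_1W^1$ over $\pi_1M$. The space $A\times G^n$ parametrizes pairs consisting of a point of $A$ and an extension to $\pi_1W^1$ of the corresponding representation. So $R$ changes by a homeomorphism of its source.

The second is to permute the relators, invert one of them, or multiply one by another. Then $R$ is composed with a homeomorphism of $G^m$ preserving $\{\pm1\}^m$. The multiplicities are permuted, up to a common sign.

The third is to conjugate a relator by an element $u$. Let $c:G\times\Omega\to\Omega$ be conjugation in the relevant coordinate, so that the new map is $c\circ(u,R)$. Since $H_{3m-4}(\Omega)=H_{3m-4}(G^m)=0$, the inclusion of $\{1\}\times\Omega$ in $G\times\Omega$ is an isomorphism on $H_{3m-1}$. Hence $c$ and the projection to $\Omega$ agree on this group, and the class of $R$ is unchanged.

The fourth is to add or remove a generator together with a relator equal to it. This exchanges $R$ and $R\times\mathrm{id}_G$. Multiplying a bounding chain by $G$ shows that the new multiplicity at $(z,\pm1)$ is the old one at $z$.
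\end{proof}

For $\gamma\in\pi_1M$, let $\eta(\gamma)\in H^3(A)$ be the pull-back by $\rho(\gamma)$ of the generator of $H^3(G)$. This generator is primitive, so $\eta$ is a homomorphism and factors through $H_1(M)$. If $\rho(\gamma)$ is nowhere central, its normalized imaginary part is a map $A\to S^2$, and we let $\alpha(\gamma)\in H^2(A)$ be the pull-back of the generator of $H^2(S^2)$. It is unchanged by conjugation in $\Map(A,G)$, because $H^2(G\times S^2)=H^2(S^2)$. These two definitions make sense whatever the dimension of $A$.

\begin{lem}\label{formula}
If there are only $2$-handles and $\rho(r_1)$ is nowhere central, then $\rho$ is admissible and
\[\kappa_\rho=\Big|\int_A\alpha(r_1)\,\eta(r_2)\cdots\eta(r_s)\Big|.\]
\end{lem}

\begin{proof}
The element $r_1$ dies in $\pi_1W$. The map $R$ takes values in $(G\setminus\{\pm1\})\times G^{s-1}$, which deformation retracts to $S^2\times G^{s-1}$, and the integral is the degree of the resulting map. Finally $S^2\times G^{s-1}$ bounds the product of a hemisphere with $G^{s-1}$, which has multiplicity $1$ at half of the central points and $0$ at the others.
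\end{proof}

The next lemma will be used to construct representations.

\begin{lem}\label{generate}
Let $A$ be a closed manifold and let $c_1,\dots,c_n\in\Map(A,G)$ be such that at each point of $A$ some $c_i$ is not central. Then every null-homotopic map $A\to G$ is a product of maps of the form $(vc_iv^{-1})(v'c_i^{-1}v'^{-1})$ with $v,v'\in\Map(A,G)$.
\end{lem}

\begin{proof}
These products form a subgroup $\Pi$. Fix $p_0\in A$, choose $i$ with $c_i(p_0)$ not central, and choose $g\in G$ whose adjoint action does not preserve the axis of $c_i(p_0)$. For $p\in A$ consider
\[\Phi_p:G^2\to G,\qquad\Phi_p(v,v')=[v,c_i(p)]\cdot g[v',c_i(p)]g^{-1}.\]
We have $\Phi_p(1,1)=1$. The image of the differential of $\Phi_{p_0}$ at $(1,1)$ is the sum of two distinct planes, so this differential is onto. The implicit function theorem gives local sections of $\Phi_p$ sending $1$ to $(1,1)$ and depending continuously on $p$ near $p_0$. Therefore $\Pi$ contains every map that is close enough to $1$ and is equal to $1$ outside a small neighborhood of $p_0$.

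By compactness and a partition of unity, writing $\exp X=\prod\exp(\chi_jX)$, the subgroup $\Pi$ contains a neighborhood of $1$ in $\Map(A,G)$. It thus contains the identity component.
\end{proof}

\section{Lagrangian caps}\label{sec:caps}

Let $b$ and $\Lambda$ be Legendrian links in a closed connected contact $3$-manifold. We say that $\Lambda$ \emph{caps} $b$ if the completion of the trace of $\Lambda$ contains disjoint properly embedded Lagrangian planes, one for each component of $b$, which coincide outside a compact set with the cylinder over $b$ in the negative end.

\begin{lem}\label{exchange}
Let $L\subset N$ be a Legendrian link and assume that $\Lambda\subset N_L$ caps $L^*$. Then there is a Liouville cobordism $Z$ with $\partial_-Z=N$ and the following property. Let $\psi$ be a contactomorphism of $N$ which is contact isotopic to the identity, and let $\bar\psi:N_L\to N_{\psi(L)}$ be the induced contactomorphism. Then $E(\psi(L))\cup Z$ is Liouville homotopic to the trace of $\bar\psi(\Lambda)$, under a diffeomorphism equal to the identity on the negative boundary.
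\end{lem}

\begin{proof}
Let $V$ be a large compact part of the completed trace of $\Lambda$, so that the planes meet $V$ in Lagrangian discs bounded by $L^*$. By the Lagrangian neighborhood theorem, a thin copy of $E(L)$ embeds symplectically onto a neighborhood of the union of $\partial_-V$ and these discs, by the identity near $\partial_-V$. Since $H^1(E(L),N_L;\R)=0$, the two Liouville forms differ by the differential of a function vanishing near $\partial_-V$. Extending this function with support in $\interior V$, we get a Liouville homotopy after which $V=E(L)\cup Z$ for a Liouville cobordism $Z$.

The map $\psi$ induces an isomorphism $E(L)\to E(\psi(L))$, equal to $\bar\psi$ at the bottom and to $\psi$ at the top. So $E(\psi(L))\cup Z$ is isomorphic to $E(L)$ glued to $Z$ by $\psi$. Moving the gluing map along a contact isotopy to the identity, with the usual rescaling and insertion of a collar, gives a Liouville homotopy to $V$.
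\end{proof}

\begin{lem}\label{cap}
For some $h$, the standard contact manifold $M_0=\#^{2h}(S^1\times S^2)$ contains a Legendrian knot $b$ and a Legendrian link $\Lambda=\Lambda_1\cup\dots\cup\Lambda_{2h}$ such that $\Lambda$ caps $b$, the $\Lambda_i$ form a basis of $H_1(M_0)$, and $b$ represents $[a_1,a_2]\cdots[a_{2h-1},a_{2h}]$ for a basis $a_1,\dots,a_{2h}$ of $\pi_1M_0$.
\end{lem}

\begin{proof}
\textit{Step 1: Lin's cap.}

Lin \cite{Lin} constructed a compact connected orientable exact Lagrangian surface $\Sigma\subset\R^4\setminus\interior B^4$ whose boundary is a stabilized Legendrian unknot in $S^3$. Let $h$ be its genus. We may take $\Sigma$ cylindrical near its boundary. By exactness and the Lagrangian neighborhood theorem, a neighborhood of $B^4\cup\Sigma$ is a Weinstein domain for a form $\lambda_{\mathrm{st}}+d\varphi$, with one $0$-handle, $2h$ handles of index $1$ and one $2$-handle, the cores lying in $\Sigma$ (compare \cite{NS}).

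Let $X_0\subset\R^4$ be the union of the handles of index $0$ and $1$, let $\Theta$ be its skeleton, which is a wedge of circles, and let $M_0=\partial X_0$. The attaching circle $b$ of the $2$-handle represents the surface relator. The stable manifold $D$ of the critical point of index $2$ is a Lagrangian plane in $\R^4\setminus\Theta$, equal near $\Theta$ to the cylinder over $b$.

\textit{Step 2: The link $\Lambda$.}

Choose disjoint Legendrian knots $\Lambda_i\subset M_0$ such that $\Lambda_i$ crosses the belt sphere of the $i$-th $1$-handle once and misses the others. After stabilizing them, we may assume that their rotation numbers vanish for the trivialization of $TX_0$ coming from $\R^4$. Attach $2$-handles to $X_0$ along $\Lambda$. They cancel the $1$-handles \cite[Proposition 12.22]{CE}, so the completion $\widehat X$ of the result admits a symplectomorphism $e:\widehat X\to\R^4$.

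The completed trace of $\Lambda$ is $\widehat X\setminus\Theta$. It is therefore enough to arrange that $e$ agrees near $\Theta$ with the inclusion $X_0\subset\R^4$, for then $e^{-1}(D)$ is the required plane.

\textit{Step 3: Adjusting $e$.}

We modify $e$ by composing it with symplectomorphisms of $\R^4$. First make it agree with the inclusion near the vertex of $\Theta$. By general position, $e(\Theta)$ is isotopic to $\Theta$ relative to a neighborhood of the vertex. Both embeddings of $X_0$ are exact, so $\lambda_{\mathrm{st}}$ has integral zero on each loop at the beginning and at the end of this isotopy.

We can keep these integrals zero at all times. To do so, add to each edge, in its symplectic normal direction, two small rapidly turning spirals of opposite senses, and adjust their amplitudes. An isotopy of the graph with constant integrals is induced by a Hamiltonian isotopy. So we may assume that $e$ is the inclusion on $\Theta$ and near the vertex.

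Along each edge, $de$ is now a loop in the stabilizer of a non-zero vector in $\mathrm{Sp}(4,\R)$. The inclusion of this stabilizer is an isomorphism on $\pi_1=\Z$. The $\Lambda_i$ bound Lagrangian discs in $\widehat X$, so their rotation numbers also vanish for the trivialization pulled back by $e$. They generate $H_1(X_0)$, hence the loops are contractible. By the uniqueness of neighborhoods of isotropic submanifolds, a last Hamiltonian isotopy makes $e$ equal to the inclusion near $\Theta$.
\end{proof}

\begin{lem}\label{ball}
Let $N$ be a closed connected tight contact $3$-manifold and let $Q\subset N$ be a smoothly embedded closed ball.
\begin{enumerate}
\item Two Legendrian isotopic knots which miss $Q$ are Legendrian isotopic in $N\setminus Q$.
\item Assume that $\Lambda$ caps $b$ in $N$ and that $b$ misses $Q$. After a Legendrian isotopy of $\Lambda$, this link misses $Q$ and caps $b$ in every closed connected contact manifold obtained from $N$ by a modification inside $Q$.
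\end{enumerate}
\end{lem}

\begin{proof}
A tight contact structure on an open $3$-ball is isomorphic to the standard one on $\R^3$ \cite{E93}, where any compact set can be shrunk by a compactly supported contact isotopy. Hence, if $U\supset Q$ is open and connected, a contact isotopy $\chi_t$ with compact support in $U$ moves $Q$ into any given non-empty open subset of $U$.

For (1), let $U$ be the complement of the two knots and move $Q$ off the track of a Legendrian isotopy between them. Then apply $\chi_1^{-1}$ to this isotopy.

For (2), call a point of $N$ \emph{free} if it is not on $\Lambda$ and its Liouville trajectory in the completed trace misses the Lagrangian planes. The other points form a closed set of measure zero. Over a ball of free points the completed trace is a symplectization disjoint from the planes, so the planes are unaffected by modifications in this ball. Move $Q$ into such a ball, with $U=N\setminus b$, and replace $\Lambda$ by $\chi_1^{-1}(\Lambda)$.
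\end{proof}

\section{Construction of the examples}\label{sec:link}

\subsection{Two isotopic knots with different meridians}

Let $h$ be as in lemma \ref{cap} and put
\[A_1=S^2\times G^{2h},\qquad A_2=G\times G^{2h}.\]
If $B,C\subset N$ are disjoint isotopic Legendrian knots, then computing the homology of $E(B\cup C)$ and $E(B)$ from both ends gives
\begin{equation}\label{eq:H1}
H_1(N_{B\cup C})/\langle\mu_B,\mu_C\rangle=H_1(N)/\langle B\rangle=H_1(N_B)/\langle B^*\rangle.
\end{equation}

\begin{prop}\label{link}
There are a closed connected contact $3$-manifold $N$, disjoint Legendrian knots $B,C\subset N$, a Legendrian link $\Lambda=\Lambda_1\cup\dots\cup\Lambda_{2h}\subset N_B$ and homomorphisms $\rho_j:\pi_1M\to\Map(A_j,G)$ for $j=1,2$, where $M=N_{B\cup C}$, with the following properties.
\begin{enumerate}
\item The knots $B$ and $C$ are Legendrian isotopic, $\Lambda$ caps $B^*$, and $M$ is Stein fillable.
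\item The maps $\rho_1(\mu_B)$ and $\rho_1(\mu_C)$ are nowhere central.
\item Let $\lambda_i\in H_1(M)$ be any classes with the same images as the $\Lambda_i$ in the group \eqref{eq:H1}. Then
\[\int_{A_1}\alpha(\mu)\,\eta(\lambda_1)\cdots\eta(\lambda_{2h})\]
is zero for $\mu=\mu_B$ and non-zero for $\mu=\mu_C$, whereas
\[\int_{A_2}\eta(\mu)\,\eta(\lambda_1)\cdots\eta(\lambda_{2h})\]
is non-zero for both.
\end{enumerate}
\end{prop}

We start from two parallel knots. We find a region $Y$ which is avoided by an isotopy between them, and whose complement carries the required representations. Then we do Legendrian surgery inside $Y$ so that the representations extend.

\begin{proof}
\textit{Step 1: Two parallel knots.}

Take $M_0$ and $b$ from lemma \ref{cap} and do Legendrian surgery on $b$. Let $B$ be the belt circle and let $H_0$ be the solid torus that replaces a tubular neighborhood of $b$. Let $C_0\subset\interior H_0$ be a standard Legendrian meridian of $b$. After the surgery, $C_0$ is Legendrian isotopic to the Legendrian push-off of $b$ \cite[Proposition 2]{DG}, which in turn is Legendrian isotopic to $B$ (see \cite{DGS}).

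Take the connected sum with three standard copies of $S^1\times S^2$ at points of $H_0$ away from $B$ and from the meridian disc of $b$ bounded by $C_0$. Call the resulting Stein fillable manifold $N^0$, and let $H_1\subset N^0$ be what $H_0$ has become. In $N^0_B$ the knot $C_0$ is an unknot with Thurston--Bennequin invariant $-1$. Hence $N^0_{B\cup C_0}$ is the standard $\#^{2h+4}(S^1\times S^2)$.

Let $\ell\subset\partial H_0$ be a meridian of $b$. The pair $(H_0,B\cup C_0)$ is the product of a circle with a disc containing two points. The circle direction is $\ell$, and it is the slope of contact $(+1)$-surgery on both knots. Thus
\[\pi_1\big(H_1\setminus(B\cup C_0)\big)=\big(\langle\ell\rangle\times F(x,y)\big)*F(u_1,u_2,u_3),\]
where $x$ and $y$ are meridians of $B$ and $C_0$, and $xy$ is a meridian $m$ of $H_0$.

\textit{Step 2: Three Borromean circles.}

For $i=1,2,3$, join $C_0$ to $B$ by an arc in $H_1$ running once through the $i$-th summand and not through the others. Let $K_i$ be disjoint ball neighborhoods of these arcs. We choose the generators $u_i$ so that the free group $\pi_1(K_i\setminus(B\cup C_0))$ has basis $y$, $u_ixu_i^{-1}$.

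In each $K_i$, move $C_0$ by a generic compactly supported Legendrian isotopy that makes it cross $B$, and stop just before it first meets $B$. Call the resulting knot $C$. The links $B\cup C_0$ and $B\cup C$ are Legendrian isotopic by an isotopy supported in the $K_i$, which we use to identify their complements.

Near the imminent crossing in $K_i$ there is a chart in $J^1(\R)$ where $B$ is the zero section and $C$ is the $1$-jet of a function $f$ with a single critical point. This point is non-degenerate, and its critical value $\varepsilon\neq0$ is as small as we like. Let $\beta$ be a fixed bump function, positive on an interval and equal to $1$ near the critical point. For $0\leq t\leq1$, the $1$-jets of $f-2t\varepsilon\beta$ sweep out an embedded disc $D_i$, which $B$ crosses once transversally. Doing this for each $i$ gives a Legendrian isotopy, with track $C\cup D_1\cup D_2\cup D_3$, from $C$ to a knot $C'$ disjoint from $B$.

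The boundary of $D_i$ consists of an arc of $C$ and an arc of $C'$. Choose an arc in $D_i$, with both ends in the interior of the former, that separates the point $B\cap D_i$ from the latter. Let $\Delta_i\subset K_i$ be a thin disc transverse to $D_i$, containing this arc in its interior and meeting $C\cup D_i$ only there. Then $\Delta_i$ misses $B\cup C'$, and $C$ crosses it twice with opposite signs. Between the two crossings $C$ goes once around $B$. So $\partial\Delta_i$ is the commutator of a meridian of $C$ and a meridian of $B$ in $K_i\setminus(B\cup C)$. In particular it represents a \emph{non-trivial} word $c_i$ in $y$ and $u_ixu_i^{-1}$.

\textit{Step 3: Turning the discs into handles.}

Join each $\partial\Delta_i$ to $\partial H_1$ by an arc $\tau_i$. We take these arcs disjoint from each other, from $B\cup C$ and the $D_j$, and, apart from their initial points, from the $\Delta_j$. Remove from $H_1$ thin regular neighborhoods of the sets $\Delta_i\cup\tau_i$, and call the result $H'$. It contains $B\cup C'$, and it differs from $H_1$ by three dents in the boundary.

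Attach to $H'$, inside the dents, three $1$-handles whose cocores are slightly shrunken copies of the $\Delta_i$. We obtain $H\subset H_1$ whose interior contains $B\cup C\cup D_1\cup D_2\cup D_3$. The belt circle of the $i$-th handle represents $c_i$.

Let $T$ be the union of $H_1$ with an exterior collar $\partial H_1\times[0,1]$. Then $T\setminus\interior H'$ is a thickened torus. Choose $m$ and $\ell$ on $\partial H_1$ meeting once and missing the dents. The annuli $S_m=m\times[0,1]$ and $S_\ell=\ell\times[0,1]$ cut the thickened torus into a ball, which contains the three handles.

\textit{Step 4: Representations on $H$ and outside $T$.}

Put $\Gamma=\Map(A_1\sqcup A_2,G)$. Denote by $g_1,\dots,g_{2h}\in\Gamma$ the coordinates of the factor $G^{2h}$. Denote by $\xi$ the first coordinate of $A_1$, viewed as a unit imaginary quaternion, and by $g_0$ the first coordinate of $A_2$.

The manifold $N^0\setminus\interior T$ is the exterior of $b$ in $M_0$. We map its fundamental group to $\pi_1M_0$, and then to $\Gamma$ by $a_i\mapsto g_i^{12}$. The curve $\ell$ goes to $1$. The curve $m$ is parallel to $b$, so it goes to an element $w$ equal, up to conjugation and inversion, to $\prod[g_{2i-1}^{12},g_{2i}^{12}]$. The commutator map of $G$ factors through $G\wedge G=S^6$, and $\pi_6(S^3)=\Z/12$. Hence $w$ is null-homotopic.

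Next we map $\pi_1(H_1\setminus(B\cup C))$ to $\Gamma$, keeping the same letters for the images. Send $\ell$ to $1$. Over $A_2$ put
\[x=g_0,\qquad y=g_0^{-1}w,\qquad u_i=1.\]
Fix $\theta$ such that rotations by $2\theta$ about two orthogonal axes generate a free group of rank $2$; it is classical that $\cos2\theta=1/3$ will do. Over $A_1$ put
\[x=e^{\theta\mathbf i},\qquad y=e^{\theta\xi},\]
and take for the $u_i$ constants, chosen as follows.

Write $\nu_i=u_i\mathbf iu_i^{-1}\in S^2$. The real part of $c_i$ is an analytic function of the angle between $\xi$ and $\nu_i$. It differs from $\pm1$ when this is a right angle, because $c_i$ is a non-trivial word. So $c_i$ is central for only finitely many values of the angle. If $\nu_2\neq\pm\nu_1$, there are only finitely many $\xi$ for which $c_1$ and $c_2$ are both central. For generic $\nu_3$, the element $c_3$ is central at none of these.

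Over $A_1$ the maps $x$ and $y$ are not surjective, so $(xy)^{-1}w$ is null-homotopic. Lemma \ref{generate} gives an identity
\begin{equation}\label{eq:planar}
w=xy\prod_{j=1}^{d}\big(v_jc_{i_j}v_j^{-1}\big)\big(v_j'c_{i_j}^{-1}v_j'^{-1}\big)
\end{equation}
over $A_1$. Over $A_2$ we have $w=xy$, so the same identity holds there with $v_j=v_j'=1$. Thus it holds in $\Gamma$.

\textit{Step 5: Joining the two representations.}

For each $j\leq d$, push a finger of $S_m$ across the handle with index $i_j$. We do this by an isotopy supported in the interior of $T\setminus H'$ and away from $S_\ell$, and keep the name $S_m$. Now $P=S_m\setminus\interior H$ is a connected planar surface. Its boundary consists of two copies of $m$ and, for each $j$, two oppositely oriented belt circles of the handle with index $i_j$. Set
\[U=H\cup S_m\cup S_\ell\cup(N^0\setminus\interior T).\]

The homomorphisms of step 4 give maps from $H\setminus(B\cup C)$ and from $N^0\setminus\interior T$ to $K(\Gamma,1)$, where $\Gamma$ is viewed as a discrete group. By \eqref{eq:planar} they extend over $P$. The rest of $U\setminus(B\cup C)$ is a single $2$-cell, namely $S_\ell$ cut along the arc $S_\ell\cap S_m$. The map extends over it because both copies of $\ell$ are sent to null-homotopic loops. The surgery slopes of $B$ and $C$ are also sent to $1$.

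Let $Y\subset N^0$ be the complement of an open regular neighborhood of $U$, and let $X=N^0_{B\cup C}\setminus\interior Y$. We have obtained a homomorphism
\[\rho:\pi_1X\to\Gamma\]
with the values prescribed in step 4, up to conjugation.

The two annuli still cut $T\setminus H'$ into a ball, and $Y$ is obtained from a slightly smaller closed ball $Q$ by drilling out the pieces of the handles. So $Y$ and $\partial Y$ are connected, and
\[Y\subset Q\subset\interior T,\qquad Q\cap(B\cup C')=\emptyset,\qquad Y\cap(C\cup D_1\cup D_2\cup D_3)=\emptyset.\]
By the last equality, $C$ is Legendrian isotopic to $C'$ in $N^0\setminus Y$. By lemma \ref{ball}(1), $C'$ is Legendrian isotopic to $B$ in $N^0\setminus Q$. Hence \emph{$C$ and $B$ are Legendrian isotopic in $N^0\setminus Y$}.

\textit{Step 6: Surgery in $Y$.}

Two compact connected oriented $3$-manifolds with the same connected boundary are related, relative to the boundary, by integral surgery on a link in the interior. This is the relative Lickorish--Wallace theorem, see \cite{Rob}. So surgery on a framed link $J_0\subset\interior Y$ turns $Y$ into a mirror copy of $X$.

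Tie small right-handed trefoils into the components of $J_0$, keeping the framings, to get a framed link $J$. On a Legendrian representative, each trefoil can be used to raise the contact framing by $2$, and stabilization lowers it by $1$. With enough trefoils we may thus take $J$ Legendrian, with the given framing equal to the contact framing minus one. Let $Y'$ be the result of Legendrian surgery on $J\subset Y$. Collapsing the exteriors of the trefoils onto solid tori gives a map $Y'\to X$ which is the identity on the boundary.

Let $N$ be the result of Legendrian surgery on $J\subset N^0$. Then $M=N_{B\cup C}=X\cup Y'$ retracts onto $X$, so $\rho$ extends to $\pi_1M$. Let $\rho_1$ and $\rho_2$ be its two components.

\textit{Step 7: Checking the properties.}

The manifold $M$ is obtained by Legendrian surgery from $N^0_{B\cup C}\simeq N^0_{B\cup C_0}$, so it is Stein fillable. By step 5, $B$ and $C$ are Legendrian isotopic in $N$. The manifold $N_B$ is obtained from $M_0$ by three connected sums and by the surgery inside $Q$, all away from $b=B^*$. Apply lemma \ref{ball}(2) to each of these four modifications. The link of lemma \ref{cap} gives a link $\Lambda\subset N_B$ which caps $B^*$ and whose components form a basis of the summand $H_1(M_0)$ of $H_1(N_B)$. This proves (1), and (2) is clear from step 4.

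The same summand has the basis $a_1,\dots,a_{2h}$, represented by curves outside $T$. Modulo $\mu_B$ and $\mu_C$, the classes $\lambda_i$ are therefore obtained from the $a_i$ by a matrix in $\mathrm{GL}_{2h}(\Z)$. Let $t_i$ be the pull-back by $g_i$ of the generator of $H^3(G)$, so that $\eta(a_i)=12t_i$.

Over $A_1$ we have $\eta(\mu_B)=\eta(\mu_C)=0$ and $\alpha(\mu_B)=0$, while $\alpha(\mu_C)$ generates $H^2(S^2)$. The first integral in (3) is thus $0$ for $\mu_B$ and $\pm12^{2h}$ for $\mu_C$. Over $A_2$, each of $\eta(\mu_B)$ and $\eta(\mu_C)$ equals $\pm t_0$, so the second integral is $\pm12^{2h}$ in both cases.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of theorem \ref{main}]
\textit{Step 1: The Weinstein structures.}

Take the data of proposition \ref{link}. Let $\psi_t$ be a contact isotopy of $N$ with $\psi_1(B)=C$, supported near the track of a Legendrian isotopy. Form the connected sum $N^{\#k}$ of $k$ copies of $N$, using small balls that lie outside the support of $\psi_t$ and consist of free points, in the sense of the proof of lemma \ref{ball}. We mark the objects of the $j$-th copy by a superscript $j$.

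Put $L=B^1\cup\dots\cup B^k$. The link $\Lambda^1\cup\dots\cup\Lambda^k$ caps $L^*$. Let $Z$ be given by lemma \ref{exchange} and set
\[W=E(L\cup C^1\cup\dots\cup C^k)\cup Z.\]
This is a connected Liouville cobordism with negative boundary $M^{\#k}$.

For $I\subset\{1,\dots,k\}$, let $\psi_I$ be the product of the maps $\psi_1^j$ for $j\in I$. Order the handles so that those with belt circles $\psi_I(L)$ come last, and apply lemma \ref{exchange} to $E(\psi_I(L))\cup Z$. We get a Liouville homotopy from $W$ to a Weinstein structure $\fW_I$ with $k(2h+1)$ critical points, all of index $2$. Its attaching circles, brought down to $M^{\#k}$, each lie in one summand. Those in the $j$-th summand are:
\begin{itemize}
\item the meridian $\mu_{B}$ if $j\in I$, and the meridian $\mu_{C}$ if $j\notin I$;
\item $2h$ circles coming from $\bar\psi_1(\Lambda)$ if $j\in I$, and from $\Lambda$ if $j\notin I$.
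\end{itemize}
Since $\psi_1$ acts trivially on $H_1(N)$, the latter circles have in both cases the same images as the $\Lambda_i$ in the group \eqref{eq:H1}.

The structures $\fW_I$ are all Liouville homotopic. The negative boundary is Stein fillable, and the positive boundary is obtained from it by Legendrian surgery. This proves (1).

\textit{Step 2: Telling them apart.}

Let $I\neq I'$, say $j\in I\setminus I'$. Let $A$ be the product of $k$ factors, the $j$-th being $A_1$ and the others $A_2$. Its dimension is
\[3k(2h+1)-1=3\chi(W,\partial_-W)-1.\]
The group $\pi_1(M^{\#k})$ is a free product of $k$ copies of $\pi_1M$. Define $\rho$ on the $j$-th copy by $\rho_1$ and on the other copies by $\rho_2$, each time using the corresponding factor of $A$.

Lemma \ref{formula} applies to $\fW_I$ and to $\fW_{I'}$, with $r_1$ the meridian in the $j$-th summand. Up to sign, the integral over $A$ is the product of $k$ of the integrals in proposition \ref{link}(3). Those over $A_2$ are all non-zero. The one over $A_1$ is zero for $\fW_I$ and non-zero for $\fW_{I'}$. Hence
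\[\kappa_\rho(\fW_I)=0\neq\kappa_\rho(\fW_{I'}),\]
and (2) follows from lemma \ref{invariance}.
\end{proof}

\begin{proof}[Proof of corollary \ref{main:cor}]
Consider a Liouville homotopy $\lambda_t$ on a compact cobordism. By Gray's theorem, the completions can be identified so that $\lambda_t=\lambda_0$ outside a compact set. Moser's argument then gives a compactly supported isotopy $\varphi_t$ such that $\varphi_t^*\lambda_t-\lambda_0$ is the differential of a compactly supported function. Pulling back by these isotopies does not change Weinstein homotopy classes. Applied to the structures $\fW_I$, this proves (1).

For (2), take $k=2$ and make the same choices in both summands. The contactomorphism of $M\#M$ that exchanges the summands takes the attaching link of $\fW_{\{1\}}$ to that of $\fW_{\{2\}}$. It therefore extends to a diffeomorphism $F$ of $W$ such that $F^*\fW_{\{2\}}$ is Weinstein homotopic to $\fW_{\{1\}}$. In particular $F^*\fW_{\{2\}}$ is Liouville homotopic to $\fW_{\{2\}}$. By the first paragraph, the extension of $F$ to the completion is isotopic to an exact symplectomorphism $f$ of the completion $\fW$ of $\fW_{\{2\}}$, preserving the Liouville form outside a compact set. Then $f^*\fW$ is Weinstein homotopic to the completion of $\fW_{\{1\}}$, and so it is not Weinstein homotopic to $\fW$.
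\end{proof}

\end{document}
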